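\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem*{remarks}{Remarks}
\newtheorem*{rmk}{Remark}
\newtheorem*{problem}{Problem}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\bp}{\mathbf{p}}
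\newcommand{\bv}{\mathbf{v}}
\newcommand{\bw}{\mathbf{w}}
\newcommand{\sm}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}

\numberwithin{equation}{section}

\begin{document}

\title{On the arithmeticity of $q$-hypergeometric Maass waveforms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Ramanujan's function $\sigma$, and many $q$-hypergeometric series found since, encode Maass waveforms of eigenvalue $1/4$ on congruence subgroups. We prove a converse. If the positive part of a Maass cusp form, of any eigenvalue and on any lattice in $\SL_2(\R)$, is a polynomial in one-fold $q$-hypergeometric series, then the lattice is commensurable with $\SL_2(\Z)$, the eigenvalue is $1/4$, and the form is invariant under a congruence subgroup. We also prove the congruence property for all such $q$-series which are quantum modular of integral or half-integral weight.
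\end{abstract}

\maketitle

\section{Introduction}

Among the entries of Ramanujan's lost notebook is the series
\[
\sigma(q):=\sum_{n\geq0}\frac{q^{\frac{n(n+1)}2}}{(-q;q)_n},
\qquad\text{where}\qquad (a;q)_n:=\prod_{j=0}^{n-1}\left(1-aq^j\right).
\]
Andrews, Dyson, and Hickerson \cite{ADH} expressed its coefficients through the arithmetic of $\Q(\sqrt6)$, and Cohen \cite{Cohen} recognized them as Fourier coefficients of a Maass waveform. Write $\tau=x+iy\in\HH$, $e(w):=e^{2\pi iw}$, and $q^\alpha:=e(\alpha\tau)$. A Maass cusp form of eigenvalue $\frac14-\nu^2$, on a lattice in $\SL_2(\R)$ having a cusp at $\infty$, has an expansion
\[
u(\tau)=y^{\frac12}\sum_{n\neq0}A(n)K_\nu(2\pi|n|y)e(nx).
\]
Here $|\re\nu|<\frac12$, and $n$ runs through a discrete subgroup of $\R$. Following Lewis and Zagier \cite{LZ}, we attach to $u$ its \emph{positive part}
\[
u^+(\tau):=\sum_{n>0}A(n)n^{\nu}q^n ,
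\]
for either choice of the sign of $\nu$. Cohen's theorem says that $q^{1/24}\sigma(q)$ is the positive part of a cusp form with $\nu=0$ on a congruence subgroup. Zagier \cite{Zagier} deduced from this that $\sigma$ is a quantum modular form.

Many more examples are now known. Li, Ngo, and Rhoades \cite{LNR} treated a further pair of series and listed ten others, for which no associated Hecke character was available. Krauel, Rolen, and Woodbury \cite{KRW} related those ten to Maass waveforms by means of Zwegers' mock Maass theta functions \cite{Zwegers}, and multiple sums of the same kind were studied in \cite{BLR,BN}. All of these works begin with identities special to the series at hand, and all of them end with the eigenvalue $1/4$ and a congruence subgroup. Nothing in the shape of a $q$-hypergeometric series points to either conclusion, and cusp forms also exist on noncongruence and nonarithmetic groups. This suggests the following problem.

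\begin{problem}
Which lattices and which eigenvalues admit a Maass cusp form whose positive part is $q$-hypergeometric?
\end{problem}

Two earlier results bear on it. Sarnak \cite{Sarnak} studied Maass forms with integer coefficients and related them to Galois representations, but his forms are assumed from the outset to be Hecke eigenforms on congruence subgroups. Calegari, Dimitrov, and Tang \cite{CDT} proved that a \emph{holomorphic} modular form with integer coefficients, on a finite index subgroup of $\SL_2(\Z)$, is a congruence form. Their proof rests on the fact that modular functions are algebraic over $\C(j)$, and this has no counterpart for $u^+$. In this paper we solve the problem for the whole ring generated by one-fold sums.

By an \emph{Eulerian series} we mean a sum
\begin{equation}\label{eq:eulerian}
\sum_{n\geq0}\zeta^nq^{An^2+Bn+C}\prod_{j=1}^{r}\left(\zeta_jq^{\alpha_j};q^{\beta_j}\right)_{\ell_jn+m_j}^{\pm1}
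\end{equation}
in which $\zeta,\zeta_j$ are roots of unity, $A,B,C,\alpha_j\in\Q$, $\beta_j\in\Q_{>0}$, and $\ell_j,m_j\in\Z_{\geq0}$. We require that no denominator vanish, and that the order in $q$ of the $n$th term tend to infinity. Let $\cE$ be the $\C$-algebra generated by these series. It contains $\sigma$, the ten series of \cite{KRW}, Ramanujan's mock theta functions, and all eta quotients, as well as all theta, partial theta, and Appell--Lerch series at torsion points. Our main result is the following.

\begin{theorem}\label{thm:main}
Let $u\neq0$ be a Maass cusp form on a lattice $\Gamma\subset\SL_2(\R)$ with a cusp at $\infty$. If $u^+\in\cE$, then $\Gamma$ is commensurable with $\SL_2(\Z)$, the eigenvalue of $u$ is $1/4$, and $u$ is invariant under a congruence subgroup of $\SL_2(\Z)$.
\end{theorem}

The congruence property is not special to Maass forms. Let $\Gamma\subset\SL_2(\Z)$ be a subgroup of finite index containing $-I$. We call a holomorphic function $F$ on $\HH$ \emph{quantum modular} of weight $k$ and multiplier $\chi$ on $\Gamma$ if, for each $\gamma=\sm abcd\in\Gamma$, the function
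\[
F(\gamma\tau)-\chi(\gamma)(c\tau+d)^kF(\tau)
\]
continues meromorphically across every real $x$ with $cx+d>0$. Powers are principal, and $\chi$ is assumed to take its values in a finite group of roots of unity.

\begin{theorem}\label{thm:quantum}
Suppose that $F\in\cE$ is quantum modular of weight $k\in\frac12\Z$ on some finite index subgroup of $\SL_2(\Z)$. Then there is an $N$ such that $F$ is quantum modular of weight $k$ on $\pm\Gamma(N)$, with the same multiplier on $\Gamma(N)$ as $\eta^{2k}$.
\end{theorem}

\begin{remarks}\
\begin{enumerate}
\item By newform theory, the coefficients of any $u$ as in Theorem \ref{thm:main} are finite linear combinations of rescaled multiplicative functions. So for cusp forms, multiplicativity of the kind found in \cite{ADH,BK} is unavoidable.
\item The proofs attach to $F$ a vector of \emph{companions}, obtained by running the summation index in \eqref{eq:eulerian} towards $-\infty$. If $F$ is quantum modular, then suitable combinations of its companions are genuine modular forms with bounded denominators, and \cite{CDT} applies to these. The companion of $\sigma$ is $2(-q;q)_\infty$. The eigenvalue $1/4$ comes from the relation $(-I)^2=I$.
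\item In examples, the modularity of bilateral companions goes back to Watson \cite{Watson}; see also \cite{BKLMR} and the renormalization procedure of \cite{LNR}. The idea that $q$-hypergeometric series transform by cocycles which extend across the real line, and that Faddeev's quantum dilogarithm proves this, is taken from Garoufalidis and Wheeler \cite{GW} and the work they build on. Lemma \ref{lem:transform} is a version of their Theorem on the generalized $q$-hypergeometric equation. We prove it directly, since we need every confluent and resonant case.
\item We do not prove that $u$ comes from Hecke characters of real quadratic fields. Nor do we treat general multiple sums, or arbitrary $q$-series with integer coefficients.
\end{enumerate}
\end{remarks}

Section \ref{sec:prelim} fixes notation and collects the results that we quote. In Section \ref{sec:proofs} we construct the companions, and then prove Theorems \ref{thm:quantum} and \ref{thm:main} in turn.

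\section{Preliminaries}\label{sec:prelim}

For $\gamma=\sm abcd$ we write $J=J_\gamma(\tau):=c\tau+d$, and we put $S:=\sm0{-1}10$ and $T:=\sm1101$. For $x\in\R$, let $\cM_x$ be the field of germs of meromorphic functions at $x$. Let $\cH_x\supset\cM_x$ be the field of germs of functions meromorphic on the upper half of a disc centered at $x$. Thus $F\in\cM_x$ means that $F$ continues meromorphically across $x$.

Let $\cA$ be the ring of holomorphic functions on $\HH$ which have an expansion in $\Z((q^{1/N}))\otimes\C$ for some $N$, and which are $O(e^{C/\im\tau})$ on $0<\im\tau\leq1$ for some $C$. It contains $\eta^{\pm1}$ and, by \cite[Theorem 3.52]{Shimura}, all holomorphic modular forms on congruence subgroups. It also contains the $\C$-algebra $\Lambda$ generated by the rational powers of $q$ and by the functions $(1-\zeta q^\alpha)^{-1}$, with $\zeta$ a root of unity and $\alpha\in\Q_{>0}$.

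\begin{theorem}[Calegari, Dimitrov, Tang \cite{CDT}]\label{thm:CDT}
If $g\in\cA$ transforms like a modular form of integral weight under a finite index subgroup of $\SL_2(\Z)$, then it does so under a congruence subgroup.
\end{theorem}

Indeed, the growth condition makes $g$ meromorphic at the cusps. For integer coefficients the statement is then \cite[Theorem 1.0.1]{CDT}, after multiplying by a power of $\eta^{24}$. In general, write $g=\sum\beta_ig_i$ with $g_i\in\Z((q^{1/N}))$ and with $\beta_i$ linearly independent over $\Q$. Each $g_i$ is a linear combination of $\operatorname{Aut}(\C)$-conjugates of $g$. These conjugates are again weakly holomorphic forms on finite index subgroups, because $\operatorname{Aut}(\C)$ permutes the finite \'etale covers of $Y(2)$.

Next, set
\[
E(w)=E(w;\tau):=(e(w);q)_\infty,\qquad \theta(w)=\theta(w;\tau):=E(w)E(\tau-w).
\]
Then $E(w+\tau)=E(w)/(1-e(w))$ and $\theta(w+\tau)=-e(-w)\theta(w)$. The transformation law of Jacobi's theta function gives
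\begin{equation}\label{eq:theta}
\theta(w/J;\gamma\tau)=\exp\left(\pi icw^2/J+\ell(w)\right)\theta(w;\tau),
\end{equation}
where $\ell$ is a polynomial of degree at most one whose coefficients are holomorphic for $J\neq0$. The corresponding fact for $E$ is due to Shintani \cite{Shintani} and Faddeev \cite{Faddeev}. We recall the argument in the form that we need.

\begin{lemma}\label{lem:faddeev}
Let $\gamma\in\SL_2(\Z)$, let $x\in\R$ satisfy $J_\gamma(x)>0$, and let $M>0$. There is a disc $\Delta$ centered at $x$ such that
\[
\Phi_\gamma(w,\tau):=E(w/J;\gamma\tau)/E(w;\tau)
\]
extends meromorphically to $\C\times\Delta$, with divisor supported on lines $w\in\Z+\Z\tau$. Moreover, $\Phi_\gamma\to1$ as $w\to\infty$ in the sector $|\re w|\leq M\im w$, uniformly for $\tau\in\Delta$.
\end{lemma}

\begin{proof}
We have $\Phi_{\gamma\gamma'}(w,\tau)=\Phi_\gamma(w/J_{\gamma'},\gamma'\tau)\Phi_{\gamma'}(w,\tau)$. Hence the pairs $(\gamma,x)$ for which the lemma holds are closed under composition and inversion. All pairs are generated in this way by the pairs $(T,x)$ and the pairs $(S,x)$ with $x>0$. For irrational $x$ this is clear. For rational $x$, the Euclidean algorithm moves $x$ and $\gamma x$ to $0$, and the matrices fixing $0$ with $J(0)>0$ are the powers of $TST$.

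Since $\Phi_T=1$, it remains to consider $S$. For $0<\epsilon<\min(1,1/x)$ and $-1<\re w<\re\tau$ we have
\[
\Phi_S(w,\tau)=\exp\int_{\epsilon-i\infty}^{\epsilon+i\infty}\frac{e(s(w+1))}{(1-e(s))(1-e(s\tau))}\frac{ds}{s}.
\]
To see this, take $\im w$ large, sum the residues at $s=n$ and $s=n/\tau$ for $n\geq1$, and use $\log E(w)=-\sum_{n\geq1}e(nw)/(n(1-q^n))$. The integral is holomorphic for $\tau$ near $x$, and the relation $\Phi_S(w+1,\tau)=(1-e((w+1)/\tau))\Phi_S(w,\tau)$ continues $\Phi_S$ to all $w$. Rotating both halves of the contour towards the positive real axis shows that the integral continues to the sector and tends to $0$ there.
\end{proof}

We also need the boundary values of a cusp form; see \cite{BLZ,LZ,Schmid}. Let $u$ be a Maass cusp form on a lattice with a cusp at $\infty$, and put $k:=1+2\nu$. Up to a fixed nonzero constant, each translate $u\circ g$ with $g\in\SL_2(\R)$ is the Poisson transform of a unique distribution vector $\cT_{u\circ g}$ in an irreducible principal series. On the real line,
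\begin{equation}\label{eq:boundary}
\cT_u(x)=u^+(x+i0)+u^-(x-i0),\qquad \cT_{u\circ g}(x)=|J_g(x)|^{-k}\,\cT_u(gx)\quad\text{for }J_g(x)\neq0,
\end{equation}
where $u^-(\tau):=\sum_{n<0}A(n)|n|^\nu q^n$ on the lower half-plane. A Schwartz function $\varphi$ on $\R$ is a smooth vector of the dual principal series. Therefore
\[
\Psi(g):=\langle\cT_{u\circ g},\varphi\rangle
\]
is a smooth vector in the cuspidal representation generated by $u$. It has mean zero, and $\sup|\Psi|$ is bounded by a Schwartz seminorm of $\varphi$. If $\varphi\neq0$ and $\sum c_j\Psi(g_jg)=0$ for all $g$, then $\sum c_j\,u\circ g_j=0$, by irreducibility.

Finally, put $g_{x,y}:=\sm{y^{1/2}}{xy^{-1/2}}0{y^{-1/2}}$. The next statement combines Ratner's orbit closure theorem \cite{Ratner} with \cite[Theorem 1.4]{Shah}.

\begin{theorem}[Ratner, Shah]\label{thm:shah}
Let $\Gamma_1,\Gamma_2\subset\SL_2(\R)$ be lattices, let $x$ be distributed according to an absolutely continuous probability measure on $\R$, and let $y=2^{-n}\to0$. If the lattices are commensurable, then $g_{x,y}$ equidistributes in $(\Gamma_1\cap\Gamma_2)\backslash\SL_2(\R)$. Otherwise $(g_{x,y},g_{x,y})$ equidistributes in $\Gamma_1\backslash\SL_2(\R)\times\Gamma_2\backslash\SL_2(\R)$.
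\end{theorem}

\section{Proofs}\label{sec:proofs}

Let $\mathcal I$ be a set with a right action of $\SL_2(\Z)$ and with integer weights $m_i$ that are constant on orbits. Assume that $\mathcal I$ has a distinguished fixed point $0$ of weight $0$. Then $\SL_2(\Z)$ acts on vectors $\bv=(v_i)_{i\in\mathcal I}$ of functions by
\[
(\bv|\gamma)_{i\gamma}(\tau):=J^{-m_i}v_i(\gamma\tau).
\]
The vector $\be$ with entry $1$ at the index $0$, and zeros elsewhere, is invariant. The following proposition is all that we shall use about the ring $\cE$.

\begin{proposition}\label{prop:companion}
Let $F\in\cE$. There are a finite set $\mathcal I$ as above, on which some $\Gamma(N)$ acts trivially, and a vector $\bv\in\cA^{\mathcal I}$ with $v_0=F$, having the following property. For $x\in\R$, let $U_x$ be the $\cM_x$-span of $\be$ and of the vectors $\bv|\gamma$ with $J_\gamma(x)>0$. Then any elements of $U_x$ which are linearly independent over $\cM_x$ are linearly independent over $\cH_x$.
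\end{proposition}

\subsection{Companions of Eulerian series}\label{sec:companions}

We begin with a normal form for \eqref{eq:eulerian}. Throughout, $z:=e(w)$. We represent $p\in(\Q/\Z)^2$ by a row vector $(\alpha,\beta)$ with $0<\alpha\leq1$, and put $p_\tau:=\alpha\tau+\beta$. Note that
\begin{equation}\label{eq:torsion}
J\,p_{\gamma\tau}\equiv(p\gamma)_\tau\pmod{\Z+\Z\tau}.
\end{equation}
A \emph{shape} is a pair $D=(\varepsilon,\delta)$ of finitely supported functions $(\Q/\Z)^2\to\Z$ such that $\delta(0)=0$ and $\kappa_0\geq0$, where
\[
\kappa_0:=-\sum_p\delta(p),\qquad\kappa_\infty:=\kappa_0-\sum_p\varepsilon(p).
\]
The action $p\mapsto p\gamma$ induces an action $D\mapsto D\gamma$ on shapes, which preserves $\kappa_0$ and $\kappa_\infty$. Define
\begin{align*}
t(w)=t_D(w;\tau)&:=\prod_pE(w+p_\tau)^{\varepsilon(p)}\theta(w+p_\tau)^{\delta(p)},\\
r(z)&:=\frac{t(w+\tau)}{t(w)}=\prod_p\left(1-ze(p_\tau)\right)^{-\varepsilon(p)}\left(-ze(p_\tau)\right)^{-\delta(p)}.
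\end{align*}
Then $t(0)$ is finite and nonzero, and $r$ behaves like a multiple of $z^{\kappa_0}$ at $0$ and of $z^{\kappa_\infty}$ at $\infty$. If $\kappa_0=0$, we define $b_D\in\Q$ by $|r(0)|=|q|^{b_D}$.

Call a product of factors $1-ze(\alpha\tau+\beta)$, with $\alpha\in\Q_{>0}$ and $\beta\in\Q$, a \emph{denominator}. A function $R(z)$ is \emph{admissible} for $D$ if it is a $\Lambda$-linear combination of functions $z^m/Q(z)$, where $Q$ is a denominator and $m\in\Z$. If $\kappa_0=0$, we require in addition that $m+b_D>0$. For such an $R$ we have the convergent series
\begin{align*}
Z_R(w)&:=\sum_{n\geq0}t(w+n\tau)R(zq^n),\\
g_R(z)&:=\frac{Z_R(w)}{t(w)}=\sum_{n\geq0}R(zq^n)\,r(z)r(zq)\cdots r(zq^{n-1}).
\end{align*}
The function $g_R$ is meromorphic on the whole $z$-plane, is regular at $z=1$, and satisfies
\begin{equation}\label{eq:g}
g_R(z)=R(z)+r(z)g_R(qz).
\end{equation}

\begin{lemma}\label{lem:normal}
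Every Eulerian series is the sum of an element of $\Lambda$ and of finitely many values $g_R(1)$, for various shapes $D$ and admissible $R$.
\end{lemma}

\begin{proof}
We may assume that the series does not terminate. Split it into residue classes modulo a sufficiently divisible integer, and remove finitely many terms from each. In each class, the quotient of consecutive terms is then the value at $z=q^n$ of a function
\[
\zeta q^bz^\kappa\prod_j\left(1-ze(\alpha_j\tau+\beta_j)\right)^{\pm1},\qquad\kappa\in\Z_{\geq0},\quad b,\beta_j\in\Q,\quad\alpha_j\in\Q_{>0}.
\]
Choose $\varepsilon$ to match the points $(\alpha_j,\beta_j)$ modulo $\Z^2$. Choose $\delta$, supported on nonzero points, so that $\prod(-ze(p_\tau))^{-\delta(p)}\in\zeta q^{b+\Z}z^\kappa$. The quotient is then $r(z)R(qz)/R(z)$, where $R$ is a power of $z$ times a quotient of two denominators. This $R$ is admissible because the orders of the terms tend to infinity. The sum over the class is a multiple of $g_R(1)$ by an element of $\Lambda$.
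\end{proof}

We now define the companions. For $P\in(\Q/\Z)^2$ and $m\in\Z$, set
\begin{equation}\label{eq:B}
B_{P,m}(R):=\frac1{t(0)}\lim_{n\to\infty}\left(\text{coefficient of }(2\pi i\xi)^m\text{ in }Z_R(P_\tau-n\tau+\xi)\right),
\end{equation}
with the following range of $m$.
\begin{itemize}
\item If $\kappa_\infty>0$, then $Z_R(w-n\tau)$ converges to the elliptic function $\sum_{j\in\Z}t(w+j\tau)R(zq^j)$. In this case we allow all $m$.
\item If $\kappa_\infty\leq0$, we allow only $m<o(P):=\varepsilon(-P)+\delta(-P)$. For large $n$, the function $t$ has order $o(P)$ at $P_\tau-n\tau$, and $R$ is regular there. So the coefficient is independent of $n$ beyond a bound which does not depend on $\tau$.
\end{itemize}
Let $\mathcal I_\infty$ consist of $0$ and of all allowed triples $(D,P,m)$. Such a triple has weight $m$, and $(D,P,m)\gamma:=(D\gamma,P\gamma,m)$. Let $\bv(D,R)$ be the vector with entry $g_R(1)$ at $0$, with entries $B_{P,m}(R)$ at $(D,P,m)$, and with zeros at all other shapes. Let $\cV_x$ be the $\cM_x$-span of $\be$ and of all the $\bv(D,R)$. We extend the notation $Z_R$, $g_R$, $\bv(D,R)$ by linearity to more general coefficients.

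\begin{lemma}\label{lem:integral}
The entries of $\bv(D,R)$ lie in $\cA$.
\end{lemma}

\begin{proof}
We may take $R=z^m/Q$, and clearly $t(0)^{-1}\in\cA$. What remains is a Laurent coefficient at $\xi=0$ of a sum of the values of $tR$ at $w=P_\tau+n\tau+\xi$. The sum is over $n\geq n_0$, or over $n\in\Z$ if $\kappa_\infty>0$. For a suitable $N$, the $n$th term is an $N$th root of unity times
\[
q^{a(n)}e(a'(n)\xi)\prod\left(1-\zeta q^\alpha e(\pm\xi)\right)^{\pm1}.
\]
Here $\zeta^N=1$ and $\alpha\in\frac1N\Z_{\geq0}$, and each $\alpha$ occurs a bounded number of times. In each direction of summation, $a(n)\in\frac1N\Z$ tends to $+\infty$ quadratically and $a'(n)\in\Z$ is $O(|n|)$. The one exception is $n\to+\infty$ with $\kappa_0=0$, where $a(n)$ tends to $+\infty$ linearly and $a'(n)$ is bounded.

It follows that a fixed coefficient in $2\pi i\xi$ lies in $\Z[e(1/N)]((q^{1/N}))$, up to an integer denominator independent of $n$. On the circle $|\xi|=\im\tau/(2N)$, the product is $O(e^{C/\im\tau})$ uniformly in $n$. Summing over $n$ and applying Cauchy's estimate gives the growth condition.
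\end{proof}

The next lemma says that a series and its companions obey one and the same transformation law.

\begin{lemma}\label{lem:transform}
If $\gamma\in\SL_2(\Z)$ and $J_\gamma(x)>0$, then $\bv(D,R)|\gamma\in\cV_x$.
\end{lemma}

\begin{proof}
We may take $R=z^m/Q$. If $\gamma$ is a power of $T$, then $t_D(w;\gamma\tau)=t_{D\gamma}(w;\tau)$ and the claim is immediate, so assume that $c\neq0$. In this proof $t$ and $r$ refer to the shape $D\gamma$. We write
\[
\widetilde t(w):=t_D(w/J;\gamma\tau),\qquad\widetilde Z(w):=Z_R(w/J;\gamma\tau),\qquad\cK:=\widetilde t/t,
\]
where $Z_R$ is formed with $D$. We shall find a disc $\Delta$ around $x$, a meromorphic function $G$ on $\C\times\Delta$, and an $\cM_x$-linear combination $R'$ of admissible functions for $D\gamma$, such that
\begin{equation}\label{eq:main}
\widetilde Z=Z_{R'}+tG\qquad(\tau\in\Delta\cap\HH).
\end{equation}
We shrink $\Delta$ freely. The estimates in Steps 1--3 are uniform for $\tau\in\Delta$.

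\smallskip
\emph{Step 1: the differences of $\widetilde Z$.}
By \eqref{eq:theta}, \eqref{eq:torsion}, and Lemma \ref{lem:faddeev}, the function $\cK$ extends meromorphically to $\C\times\Delta$, with divisor on lines $w\in\Q+\Q\tau$. As $w\to\infty$ with $|\re w|\leq2|\im w|$, we have
\begin{equation}\label{eq:K}
\cK(w)\sim\begin{cases}\exp\left(-\pi i\kappa_0cw^2/J+\ell_0(w)\right)&\text{if }\im w>0,\\
\exp\left(-\pi i\kappa_\infty cw^2/J+\ell_\infty(w)\right)&\text{if }\im w<0,\end{cases}
\end{equation}
with $\ell_0,\ell_\infty$ of degree at most one. For the second line, use $E(w)=\theta(w)/E(\tau-w)$.

For $\lambda\in\{1,\tau\}$, put
\[
h_\lambda(w):=\frac{\widetilde Z(w)-\widetilde Z(w+\lambda)}{t(w)}.
\]
Since $\lambda/J\in\Z+\Z\gamma\tau$, the numerator is a finite sum, and $h_\lambda$ is $\cK$ times a rational function of $e(w/J)$. Thus $h_\lambda$ also extends to $\C\times\Delta$ with poles on lines $w\in\Q+\Q\tau$, and $|h_\lambda|\leq|\cK|e^{O(|w|)}$ far out in the two sectors.

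If $\kappa_0=0$, we need a sharper bound in the upper sector. Put $b':=b_{D\gamma}$. In this case $e^{\ell_0}$ is the quotient of the theta parts of $\widetilde t$ and $t$. The absolute values of these theta parts become $(\Z+\Z\tau)$-periodic when divided by $|e(w/J)|^{b_D}$ and by $|z|^{b'}$, respectively. Hence $\ell_0(w)=2\pi i(b_D/J-b')w+\ell_0(0)$. The rational factor of $h_\lambda$ is $O(|e(w/J)|^m)$, and $m+b_D>0$. So for some $\rho>0$,
\begin{equation}\label{eq:hbound}
h_\lambda(w)=O\big(|z|^{-b'}|e(w/J)|^{m+b_D}\big)=O\big(|z|^{-b'+\rho}\big).
\end{equation}

\smallskip
\emph{Step 2: the function $G$.}
Choose an upward contour $\mathcal C$ which is a graph over the imaginary axis and whose two ends are rays of slope $\pm1$. Choose the two signs so that each Gaussian factor in \eqref{eq:K}, if present, decays along the corresponding end. For $\tau=x$ the poles of $h_1$ form a discrete subset of $\R$. We may therefore assume that $\mathcal C$ avoids the poles of $h_1$ for all $\tau\in\Delta$.

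Fix $z_1\neq0$ outside $e(\mathcal C)$ and a large integer $M$. Let $m_0:=0$ if $\kappa_0>0$. If $\kappa_0=0$, let $m_0$ be the integer with $0<m_0+b'\leq1$. For $w$ between $\mathcal C$ and $\mathcal C+1$, define
\[
G(w):=\int_{\mathcal C}h_1(s)\left(\frac{z-z_1}{e(s)-z_1}\right)^M\frac{e(m_0(w-s))}{e(w-s)-1}\,ds .
\]
Suppose that $w$ stays away from $\mathcal C+\Z$. If $\kappa_0>0$, the last fraction is bounded. If $\kappa_0=0$, it is $O(|e(w-s)|^{-b'+\rho'})$, where we fix $0<\rho'<\min(\rho,m_0+b')$. The integral therefore converges at the upper end, by Gaussian decay or by \eqref{eq:hbound}. It converges at the lower end because $M$ is large.

The jump formula for Cauchy integrals gives
\[
G(w)-G(w+1)=h_1(w).
\]
This continues $G$ meromorphically to $\C\times\Delta$, with poles on lines $w\in\Q+\Q\tau$. Far out on either end of $\mathcal C$, and within any fixed distance of it, $G$ is holomorphic and satisfies
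\begin{equation}\label{eq:Gbound}
|G(w)|\leq e^{O(|w|)},\qquad\text{and}\quad G(w)=O\big(|z|^{-b'+\rho'}\big)\text{ at the upper end if }\kappa_0=0.
\end{equation}
These bounds follow from the estimates just given, together with a local shift of the contour and the difference equation.

\smallskip
\emph{Step 3: the function $R'$.}
By construction, $X:=\widetilde Z-tG$ is $1$-periodic, and
\[
X(w)-X(w+\tau)=t(w)R',\qquad R':=h_\tau(w)-G(w)+r(z)G(w+\tau).
\]
Hence $R'$ is $1$-periodic in $w$, first for $\tau\in\HH$ and then for all $\tau\in\Delta$. In the strip between $\mathcal C$ and $\mathcal C+1$ it has finitely many polar lines, and it grows at most exponentially. So $R'$ is a Laurent polynomial in $z$, with coefficients holomorphic on $\Delta$, divided by a product of factors $1-ze(\alpha\tau+\beta)$ with $\alpha,\beta\in\Q$. If $\kappa_0=0$, then by \eqref{eq:hbound} and \eqref{eq:Gbound} only powers $z^j$ with $j+b'>0$ occur in the numerator.

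Replacing $(G,R')$ by $(G+R',\,r(z)R'(qz))$ replaces $X(w)$ by $X(w+\tau)$ and preserves \eqref{eq:Gbound}. It raises each $\alpha$ by $1$, and the new factors coming from $r$ have $\alpha>0$. After finitely many such replacements, $R'$ is a combination of admissible functions.

\smallskip
\emph{Step 4: conclusion.}
Fix $\tau\in\Delta\cap\HH$. The function $X-Z_{R'}$ is elliptic. Let $w$ tend to infinity through a generic coset of $\Z+\Z\tau$, within a bounded distance of the upper end of $\mathcal C$. Then $\im w$ and $\im(w/J)$ tend to $+\infty$, so $Z_{R'}(w)$ and $\widetilde Z(w)$ are tails of convergent series and tend to $0$. Also $tG\to0$ by \eqref{eq:Gbound}, because $t$ has Gaussian decay if $\kappa_0>0$, and $|t|\asymp|z|^{b'}$ if $\kappa_0=0$. Thus $X=Z_{R'}$, which is \eqref{eq:main}.

By \eqref{eq:main}, the line $w=0$ is not a pole of $G$. It does not lie in the divisor of $\cK$ either. So $G(0)\in\cM_x$ and $\cK(0)\in\cM_x^\times$.

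Now expand \eqref{eq:main} at points of $(P\gamma)_\tau+\Z+\Z\tau$ which tend to infinity within a bounded distance of the lower end of $\mathcal C$. The term $tG$ contributes nothing to the limits \eqref{eq:B}. For $\kappa_\infty\leq0$ this is because $G$ is holomorphic at these points. For $\kappa_\infty>0$ it is because $tG\to0$ on small circles around them. By \eqref{eq:torsion}, the $m$th coefficient of $\widetilde Z$ tends to $\widetilde t(0)J^{-m}B_{P,m}(R)(\gamma\tau)$. Together with the value of \eqref{eq:main} at $w=0$, this gives
\[
\cK(0)\cdot\bv(D,R)|\gamma=\bv(D\gamma,R')+G(0)\,\be.\qedhere
\]
\end{proof}

We next show that the companions vanish only when the series telescopes.

\begin{lemma}\label{lem:disjoint}
Elements of $\cV_x$ which are linearly independent over $\cM_x$ are linearly independent over $\cH_x$.
\end{lemma}

\begin{proof}
Fix a shape and admissible functions $R_1,\dots,R_n$. We claim that there are a denominator $Q$ and an integer $d$ with the following property. For every $\tau\in\HH$ and every $\C$-linear combination $R$ of the $R_j$,
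\begin{equation}\label{eq:telescope}
\text{all }B_{P,m}(R)\text{ vanish}\iff Qg_R\text{ is a Laurent polynomial in $z$ of degree}\leq d.
\end{equation}
The implication from right to left is clear from $Z_R=tg_R$.

For the converse, note that the nonzero poles of $g_R$ have bounded order and lie on finitely many sequences $w=P_\tau-n\tau$, $n\geq1$, with $\im w<0$. If $\kappa_\infty\leq0$, the vanishing of the $B_{P,m}$ says that $g_R$ is regular at these points for all $n$ beyond a fixed bound. As $r$ is bounded at $\infty$, equation \eqref{eq:g} then shows that $g_R$ has polynomial growth. If $\kappa_\infty>0$, the bilateral sum vanishes, so
\[
g_R(z)=-\sum_{n\geq1}\frac{R(zq^{-n})}{r(zq^{-1})\cdots r(zq^{-n})},
\]
and the same two conclusions follow. In both cases $Qg_R$ is a Laurent polynomial, for a fixed $Q$. Finally, if $g_R$ has larger degree at $\infty$ than $R$, then \eqref{eq:g} forces $\kappa_\infty=0$ and $r(\infty)q^{\deg g_R}=1$. This determines $\deg g_R$ independently of $\tau$, and proves \eqref{eq:telescope}.

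By \eqref{eq:g}, the Laurent coefficients of $Qg_{R_j}$ at $z=0$ lie in $\Lambda\subset\cM_x$. Now take $\bv_1,\dots,\bv_n\in\cV_x$ and $\phi_1,\dots,\phi_n\in\cH_x$. By \eqref{eq:telescope}, applied to each shape that occurs, the vanishing of $\sum\phi_j\bv_j$ at all indices other than $0$ is a system of linear equations for the $\phi_j$ with coefficients in $\cM_x$. When these hold, each $g_R(1)$ that occurs is a finite sum of Laurent coefficients divided by $Q(1)$. So the vanishing of the entry at $0$ is one more such equation. A linear system over $\cM_x$ with a nonzero solution over $\cH_x$ has one over $\cM_x$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:companion}]
By Lemma \ref{lem:normal}, for some $n$ the function $F$ is the entry at $(0,\dots,0)$ of a $\Lambda$-linear combination $\bv$ of tensors $\bv_1\otimes\dots\otimes\bv_n$, where each factor is $\be$ or some $\bv(D,R)$. The index set is $\mathcal I_\infty^n$, with weights added. By Lemma \ref{lem:integral}, the entries of $\bv$ lie in $\cA$. By Lemma \ref{lem:transform}, we have $\bv|\gamma\in\cV_x^{\otimes n}$ whenever $J_\gamma(x)>0$. Lemma \ref{lem:disjoint} passes to $\cV_x^{\otimes n}$, as one sees by taking tensors of a basis.

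It remains to pass to finitely many indices. Let $\mathcal D$ be the union of the orbits of the shapes that occur. Choose $N$ and $M$ such that these shapes are supported on $N$-torsion points, all $|o(P)|$ are at most $M$, and the relevant $Z_R$ have poles only at $N$-torsion points, of order at most $M$. Consider the vectors indexed by $\mathcal I_\infty$ with the following three properties:
\begin{itemize}
\item the entries with $D\notin\mathcal D$ or with $m<-M$ vanish;
\item the entries with $m<0$ and $NP\neq0$ vanish;
\item for each $D$ with $\kappa_\infty>0$, the entries are the Laurent coefficients of an elliptic function.
\end{itemize}
They form an $\SL_2(\Z)$-stable vector space containing all the factors $\bv_j$. An elliptic function is determined by its principal parts and one constant term. So such a vector is determined by its entries on the finite stable set
\[
\mathcal I_0:=\{0\}\cup\{(D,P,m)\in\mathcal I_\infty: D\in\mathcal D,\ NP=0,\ |m|\leq M\}.
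\]
Restriction to $\mathcal I:=\mathcal I_0^n$ therefore preserves linear independence, and $\Gamma(N)$ acts trivially on $\mathcal I$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:quantum}}\label{sec:quantum}

Fix $F\in\cE$, and let $\bv$, $N\geq3$, and $U_x$ be as in Proposition \ref{prop:companion}. An accidental identity may cause the entry at $0$ of a vector in $U_x$ to continue across $x$, even though its other entries do not vanish. We first show that all such identities are accounted for by modular forms.

\begin{lemma}\label{lem:subspace}
Over the field of meromorphic functions on $\HH$, there is a space $\cS$ of vectors indexed by $\mathcal I$ with the following properties.
\begin{enumerate}
\item[(i)] The space $\cS$ is stable under $\SL_2(\Z)$.
\item[(ii)] The quotients of its Pl\"ucker coordinates are modular forms of integral weight on $\Gamma(N)$, meromorphic on $\HH$ and at the cusps.
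\item[(iii)] For $x\in\R$ and $\bw\in U_x$, we have $w_0\in\cM_x$ if and only if $\bw$ lies in the $\cH_x$-span of $\cS$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $W_x:=\{\bw\in U_x:w_0\in\cM_x\}$. This space contains $\be$, and its dimension over $\cM_x$ is at most $|\mathcal I|$. If $J_\gamma(x)>0$, then $\bw\mapsto\bw|\gamma$ maps $W_{\gamma x}$ bijectively to $W_x$. Hence $\dim W_x$ is constant on $\SL_2(\Z)$-orbits.

By Proposition \ref{prop:companion}, a basis of $W_x$ has a nonzero maximal minor. So it remains independent in $W_{x'}$ for $x'$ near $x$. Since every orbit is dense, $\dim W_x$ is constant. The $\cH_x$-spans of the $W_x$ thus fit together into a meromorphic family $\cS$ of subspaces along the upper side of $\R$. This family satisfies $\cS|\gamma=\cS$ near each $x$ with $J_\gamma(x)>0$. Property (iii) follows from Proposition \ref{prop:companion}.

To extend $\cS$ to $\HH$, we work at $x=0$. Choose a basis of $W_0$ consisting of combinations of $\be$ and the $\bv|\gamma$ whose coefficients are holomorphic at $0$. Let $\bp$ be its exterior product. Then $\bp$ is holomorphic on a half-disc at $0$, and it is $O(e^{C/\im\tau})$ there. The matrix $\gamma_0:=\sm10N1$ preserves $W_0$, so $\bp|\gamma_0=\mu\bp$ with $\mu\in\cM_0^\times$. Since $\gamma_0S=ST^{-N}$, the vector $\bp^*:=\bp|S$ satisfies
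\[
\bp^*(\tau-N)=\mu(-1/\tau)\,\bp^*(\tau)\qquad(\tau\in\HH,\ |\tau|\text{ large}).
\]
The quotients of the entries of $\bp^*$ are therefore $N$-periodic, so they extend meromorphically to $\HH$. This extends $\cS$ to $\HH$. By the identity theorem, the extension agrees with the family constructed above along all of $\R$, and it satisfies (i).

The quotients of Pl\"ucker coordinates now transform like modular forms on $\Gamma(N)$. The slash action of $\SL_2(\Z)$ permutes them up to sign, so for (ii) it suffices to consider the cusp $\infty$. By (i), the vector $\bp^*$ is a Pl\"ucker vector for $\cS$ there. It is $O(e^{C\im\tau})$ high up in the strip $0\leq\re\tau\leq N$. Write
\[
\log\mu(-1/\tau)=a\log\tau+a_0+a_1/\tau+O(\tau^{-2}),\qquad a\in\Z.
\]
For large $\im\tau$, the equation $L(\tau-N)-L(\tau)=\log\mu(-1/\tau)$ has a holomorphic solution
\[
L(\tau)=-\frac aN\,\tau\log\tau+c_0\tau+c_1\log\tau+O(1).
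\]
Indeed, the constants $c_0,c_1$ can be chosen so that the first three terms leave an error $O(\tau^{-2})$, and this error can be summed over $\tau+N\Z_{>0}$. As $a$ is real, $\re L=O(\im\tau)$ in the strip. So $e^{-L}\bp^*$ is holomorphic, $N$-periodic, and $O(e^{C'\im\tau})$. It is therefore meromorphic in $q^{1/N}$ at $0$, which proves (ii).
\end{proof}

We write $\equiv$ for congruence modulo $\cS$.

\begin{lemma}\label{lem:weight}
Suppose that $F$ is quantum modular of weight $k\in\C$ and multiplier $\chi$ on $\Gamma$, and that $F\notin\cM_x$ for some $x\in\R$. Then
\begin{equation}\label{eq:transfer}
\bv|\gamma\equiv\chi(\gamma)J^k\bv
\end{equation}
for every $\gamma\in\Gamma$ not of the form $-T^n$, and $\bv|(-I)\equiv\pm\bv$. If $\chi=1$, then $k\in\Z$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:subspace}(iii) we have $\bv\not\equiv0$. Given $\gamma$, choose $x$ with $J_\gamma(x)>0$. The vector $\bv|\gamma-\chi(\gamma)J^k\bv$ lies in $U_x$, and its entry at $0$ lies in $\cM_x$. So \eqref{eq:transfer} holds near $x$, and hence on $\HH$.

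Now take $\gamma\in\Gamma$ with $c>0$, so that $(-J)^k=e^{-\pi ik}J^k$ on $\HH$. Comparing \eqref{eq:transfer} for $\gamma$ and for $-\gamma$ gives
\[
\bv|(-I)\equiv\frac{\chi(-\gamma)}{\chi(\gamma)}\,e^{-\pi ik}\,\bv.
\]
Since $(-I)^2=I$, the constant on the right is $\pm1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:quantum}]
If $F\in\cM_x$ for all $x$, there is nothing to prove, so we may apply Lemma \ref{lem:weight}. Choose a subset $\mathcal I'\subset\mathcal I$ whose Pl\"ucker coordinate for $\cS$ is nonzero. Every vector is congruent to a unique vector that vanishes on $\mathcal I'$. For $\bv$, the entries of this reduced vector are
\[
\overline v_i=v_i-\sum_{j\in\mathcal I'}\phi_{ij}v_j\qquad(i\notin\mathcal I'),
\]
where the $\phi_{ij}$ are, up to sign, quotients of Pl\"ucker coordinates. Reduction commutes with $\Gamma(N)$, because this group preserves $\cS$ and fixes each index.

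By Lemma \ref{lem:subspace}(ii), there is a holomorphic modular form $f\neq0$ on $\Gamma(N)$, of some weight $\ell$, such that all the $f\phi_{ij}$ are holomorphic modular forms. Then
\[
f_i:=\eta^{-2k}f\,\overline v_i\in\cA .
\]
By \eqref{eq:transfer}, $f_i$ transforms with weight $\ell+m_i$ under $\Gamma\cap\Gamma(N)$, up to roots of unity of bounded order. It is therefore modular on a subgroup of finite index. By Theorem \ref{thm:CDT}, all the $f_i$ are modular on $\Gamma(N')$ for some multiple $N'$ of $N$. This says that
\[
\bv|\gamma\equiv\left(\frac{\eta(\gamma\tau)}{\eta(\tau)}\right)^{2k}\bv\qquad(\gamma\in\Gamma(N')).
\]
Since $\bv|(-I)\equiv\pm\bv$, the same congruence holds up to sign for $-\gamma$. Lemma \ref{lem:subspace}(iii) turns these congruences into the quantum modularity of $F$ on $\pm\Gamma(N')$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}\label{sec:maass}

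Let $u$ and $\Gamma$ be as in the theorem. We may assume that $-I\in\Gamma$. Put $k:=1+2\nu$ and $(u^+|g)(\tau):=J_g(\tau)^{-k}u^+(g\tau)$. We need to know that analytic relations among translates of $u^+$ come from linear relations among translates of $u$.

\begin{lemma}\label{lem:independent}
Let $g_1,\dots,g_n\in\SL_2(\R)$ and $x_0\in\R$ satisfy $J_{g_j}(x_0)>0$. Suppose that $c_j\in\cM_{x_0}$ and $\sum_jc_j\cdot u^+|g_j\in\cM_{x_0}$. Partition the indices according to the commensurability class of $g_j^{-1}\Gamma g_j$. Then for all $x$ in some interval near $x_0$, and for each part $\Pi$ of the partition,
\[
\sum_{j\in\Pi}c_j(x)\,u\circ g_j=0 .
\]
\end{lemma}

\begin{proof}
Choose an open interval $I_1$ near $x_0$ across which the $c_j$ and the given sum are holomorphic. Choose a smooth function $\psi$ with compact support in $I_1$ that equals $1$ on a compact interval $I_2$. By \eqref{eq:boundary}, the distribution $\sum c_j\cT_{u\circ g_j}$ is, on $I_1$, the boundary value from below of a holomorphic function of polynomial growth. So the Fourier transform of its product with $\psi$ decays rapidly at $+\infty$.

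Let $\varphi\neq0$ be a Schwartz function whose Fourier transform is supported in $[-2,-1]$. Pair the above product with $\varphi((\,\cdot\,-x)/y)$ and change variables. We find that
\[
\sum_j\left\langle\cT_{u\circ g_jg_{x,y}},\ (\psi c_j)(x+y\,\cdot\,)\,\varphi\right\rangle\longrightarrow0\qquad(y\to0),
\]
uniformly for $x\in I_2$. The $j$th test function converges to $c_j(x)\varphi$ in the Schwartz space, uniformly in $x$. By the seminorm bound of Section \ref{sec:prelim}, it follows that
\[
\int_{I_2}\Big|\sum_jc_j(x)\Psi(g_jg_{x,y})\Big|^2dx\longrightarrow0 .
\]
We evaluate this limit by Theorem \ref{thm:shah}. The cross terms between different parts tend to zero, because $\Psi$ has mean zero. What remains is
\[
\sum_\Pi\int_{I_2}\int_{\Gamma_\Pi\backslash\SL_2(\R)}\Big|\sum_{j\in\Pi}c_j(x)\Psi(g_jg)\Big|^2dg\,dx=0,
\]
where $\Gamma_\Pi:=\bigcap_{j\in\Pi}g_j^{-1}\Gamma g_j$ and $dg$ is the invariant probability measure. Each inner sum therefore vanishes identically, and the lemma follows by irreducibility.
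\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Apply Proposition \ref{prop:companion} to $F=u^+$, and fix an irrational $x_0$. For each $\gamma\in\SL_2(\Z)$, one of $\pm\gamma$ has $J(x_0)>0$. The space $U_{x_0}$ has dimension at most $|\mathcal I|$. Taking entries at $0$, we see that any $|\mathcal I|+1$ of the corresponding functions $u^+|\gamma$ are linearly dependent over $\cM_{x_0}$. By Lemma \ref{lem:independent}, the forms $u\circ\gamma$ span a finite-dimensional space over $\C$, and the lattices $\gamma^{-1}\Gamma\gamma$ fall into at most $|\mathcal I|$ commensurability classes.

Let $\Gamma_1$ be the stabilizer in $\SL_2(\Z)$ of the class of $\Gamma$, so that $\Gamma_1$ has finite index. Let $V$ be the span of the forms $u\circ\gamma$ with $\gamma\in\Gamma_1$, and let $\Gamma_2\subset\SL_2(\R)$ be the subgroup fixing $V$ pointwise. Since $V$ is finite-dimensional, $\Gamma_2$ contains a lattice commensurable with $\Gamma$. Also, $\Gamma_2$ is closed, and it is proper because $u$ is not constant. By Borel density, $\Gamma_2$ is itself a lattice. Its normalizer is then a lattice containing both $\Gamma_1$ and $\Gamma_2$. Hence $\Gamma$ is commensurable with $\SL_2(\Z)$.

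Now let $\gamma\in\Gamma\cap\SL_2(\Z)$. Then $\cT_{u\circ\gamma}=\cT_u$. By \eqref{eq:boundary}, on the set $J_\gamma(x)>0$ the boundary value of $u^+|\gamma-u^+$ from above is also a boundary value from below. So $u^+|\gamma-u^+$ continues holomorphically across this set. That is, $u^+$ is quantum modular of weight $k$ and trivial multiplier on $\Gamma\cap\SL_2(\Z)$. By Lemma \ref{lem:independent} with $n=1$, we have $u^+\notin\cM_{x_0}$. Lemma \ref{lem:weight} now gives $k\in\Z$. As $|\re\nu|<\frac12$, we conclude that $k=1$ and $\nu=0$, so the eigenvalue is $1/4$.

Finally, the multiplier of $\eta^2$ is trivial on $\Gamma(12)$. By Theorem \ref{thm:quantum}, there is an $N\geq3$ such that $u^+|\gamma-u^+\in\cM_x$ whenever $\gamma\in\Gamma(N)$ and $J_\gamma(x)>0$. Lemma \ref{lem:independent} then gives $u\circ\gamma=u$ for all $\gamma\in\Gamma(N)$.
\end{proof}

\begin{rmk}
The companions can also be used to prove quantum modularity, without Hecke characters or indefinite theta series. For $\sigma$, take $p=(1,\frac12)$, $\varepsilon(p)=1$, $\delta(p)=-1$, and $R=1$. Then
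\[
t(w)=\frac1{(-1/z;q)_\infty},\qquad r(z)=\frac{qz}{1+qz},\qquad g_R(1)=\sigma(q).
\]
Here $\kappa_\infty=0$ and $o(P)=0$ for all $P$. The only nonzero companion is
\[
B_{p,-1}=\frac{(-1;q)_\infty}{(q;q)_\infty}\sum_{n\geq0}\frac{(-1)^nq^{\frac{n(n+1)}2}}{(q;q)_n}=2(-q;q)_\infty,
\]
by Euler's identity. Put $\bv:=q^{1/24}\bv(D,R)$, and let $\chi$ be the multiplier of $\eta(2\tau)/\eta(\tau)$. The group $\Gamma_0(2)$ fixes $p$, so for $\gamma\in\Gamma_0(2)$ the vector $\bv|\gamma-\chi(\gamma)J\bv$ is a multiple of $\be$. By Lemmas \ref{lem:transform} and \ref{lem:disjoint}, the factor lies in $\cM_x$ whenever $J_\gamma(x)>0$. Thus $q^{1/24}\sigma(q)$ is quantum modular of weight $1$ on $\Gamma_0(2)$, in agreement with \cite{Zagier}.
\end{rmk}

\end{document}
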